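# Minimum-Cost Flow in Almost-Linear Time from Static Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva that exact minimum-cost flow can be computed in time $m^{1+o(1)}\log U\log C$. Previous proofs maintain an approximation of a weighted graph under edge insertions and deletions. We show that deletions are unnecessary. Our algorithm repeatedly rebuilds the top of a shallow tree with a static routine. Apart from textbook facts, the only result used without proof is the Benczúr–Karger cut sparsifier.

## 1. Introduction

We prove the main theorem of [1] in the following form.

**Theorem 1.** Consider a directed graph with $m$ arcs, integer demands, integer lower and upper capacities of absolute value at most $U$, and integer costs of absolute value at most $C$, where $U,C\ge2$. A randomized algorithm finds an exact minimum-cost flow, or reports that no feasible flow exists. The answer is always correct, and with high probability the running time is
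$$m\cdot\exp\!\big(O((\log m)^{3/4}(\log\log m)^{1/4})\big)\cdot\log U\log C\;=\;m^{1+o(1)}\log U\log C .$$

In particular, maximum flow takes time $m^{1+o(1)}\log U$.

### Previous proofs

The original proof [1] reduces the problem to a sequence of minimum-ratio cycle problems. It solves them with dynamic low-stretch forests, a dynamic spanner built from expander decompositions and decremental shortest paths, link-cut trees, and a "rebuilding game". It was derandomized in [2] and made modular in [3]. To our knowledge, the simplest approaches to date are these.

- Van den Brand, Chen, Kyng, Liu, Meierhans, Probst Gutenberg and Sachdeva [4] work in the dual, with cuts in place of cycles. They need a fully dynamic tree cut sparsifier, built from a capacitated dynamic expander hierarchy. Their time $m\exp(O((\log m)^{3/4}\log\log m))$ for polynomially bounded data is the best previous bound we know.
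- Kyng, Meierhans, Probst Gutenberg and Sulser [5] extract minimum-ratio cycles directly from the fully dynamic distance oracle of [6].
- Li and Wice [7] give a short replacement for the outer interior point method in the case of maximum flow. They use the data structure of [4] as a black box.

The combinatorial algorithm of Haeupler, Jiang and Saranurak [8] takes time $n^{2+o(1)}$, which is almost linear for dense graphs.

### What is new

In [1–5, 7] the main difficulty lies in a fully dynamic graph data structure. Our proof has no such structure, and it uses no expanders, spanners, low-stretch spanning trees, distance oracles or link-cut trees. Three ideas replace them.

1. **Never delete.** We shift vertex potentials across cuts whose excess is large compared with their weight. When the weight of an arc changes, we insert a new copy and leave the old one. Old copies only make the steps more cautious. They may block all steps, but then a polynomially bounded distance to the optimum has halved since those copies were made, unless it is already small. So $O(\log m)$ consecutive rebuilds remove the obstruction (Lemma 8).
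2. **Update one random arc per step.** This replaces the data structures that detect which arcs have changed (Lemma 6).
3. **Rebuild on a random schedule that ignores the data.** Then one tree suffices, and it only has to be good in expectation for one fixed vector (Lemmas 7 and 8). Such trees have an elementary construction.

Sections 3 and 4 contain the new argument. Sections 5 and 6 give full proofs of the static construction and of the routine reductions. Our running time is no worse than that of [4]. We do not recover the deterministic or dynamic results of [2–5].

**Borrowed ideas.** Cheap $\ell_1$ steps and the use of the unknown optimum as a witness come from [1], and our halving argument descends from its rebuilding game. Steps along cuts come from [4]. Our formula for the flow is a two-sided version of the one in [7]. Absorbing insertions by rebuilding a small part of a sparsifier follows the incremental algorithms of [9]. Section 5 is a variant of constructions of Räcke [10] and Mądry [11], with the ball growing of [12]. Section 6 uses isolation as in [13] and classical scaling [14, 15].

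## 2. Setup

We assume $m$ exceeds a large constant. Let $L=\lceil K\log m\rceil$, where the constant $K$ is large enough that $2^L$ exceeds every quantity written $m^{O(1)}$ below. Those exponents do not depend on $K$. As in the scaling reduction of [1], arithmetic on $O(\log(mUC))$-bit integers has unit cost. Outside Section 6, all numbers have polylogarithmically many bits in $m$.

**Cut sparsification** (Benczúr and Karger [16], with sampling parameter $\Theta(\log(n/\delta))$ and rescaled). *Given a weighted undirected graph with $n$ vertices and $q$ edges, in time $q\operatorname{polylog}(q/\delta)$ one can select edges and increase their weights so that the following holds with probability at least $1-\delta$. There are $O(n\log(n/\delta))$ selected edges, and in every cut they weigh between one and two times the original weight of the cut.*

We take $\delta=m^{-3}$ and analyse this routine as though its output were conditioned on success. Each attempt of our algorithm calls it fewer than $m^2$ times, so this changes probabilities by $o(1)$. Section 6 verifies the result of every attempt.

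### Static trees

For a weighted undirected graph $H$, let $\partial X$ be the set of edges with exactly one end in $X$, and put
$$\|z\|_H=\sum_{e=vv'}w_e\,|z_v-z_{v'}| .$$
If $z$ is given on only some vertices, $\|z\|_H$ is the minimum over all extensions. This is a seminorm.

A *hierarchy* of $H$ is a rooted tree $R$ whose leaves are the vertices of $H$. Each edge $a$ of $R$ has weight $w_a=w(\partial X_a)>0$, where $X_a$ is the set of leaves below $a$. The triangle inequality along paths of $R$ gives
$$\|z\|_H\le\|z\|_R. \tag{1}$$

**Lemma 2** (proved in Section 5). There is $\alpha=\exp(O(\sqrt{\log m\log\log m}))$, with $\alpha\ge L$, such that the following holds. Let $H$ be a connected loopless multigraph with $q\le m^2$ edges and weights between $m^{-O(1)}$ and $m^{O(1)}$. In time $O(\alpha q)$ we can sample a hierarchy $R$ of depth at most $\alpha$ such that $\mathbb E\|z\|_R\le\alpha\|z\|_H$ for every fixed $z$.

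### Flows and potentials

A feasible flow on $(V,E)$ satisfies $0\le f\le u$ and has net inflow $b_v$ at each vertex $v$. A *potential* $y\in\mathbb R^V$ gives the arc $e=(v,v')$ the reduced cost $s_e=c_e+y_v-y_{v'}$. A feasible flow and a potential form an *optimal pair* if $f_e=0$ whenever $s_e>0$, and $f_e=u_e$ whenever $s_e<0$. By linear programming duality, these are exactly the pairs of primal and dual optima.

**Proposition 3.** Consider a loopless instance with at most $m$ vertices, at most $m$ arcs, positive capacities, and integer data bounded by $m^{O(1)}$. Suppose some optimal flow $f^*$ satisfies $1\le f_e^*\le u_e-1$ on the arcs of a spanning tree $\tau$. Then an optimal potential can be found with probability at least $3/4$ in time $m\exp(O(\sqrt{\log m\log\alpha}))$.

The algorithm does not know $f^*$ or $\tau$. Let $y^*$ be an optimal potential, with reduced costs $s^*$. Since $s^*=0$ on $\tau$, the differences $y^*_v-y^*_{v'}$ are uniquely determined integers of size $m^{O(1)}$. Define
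$$\operatorname{gap}(y)=\sum_e\operatorname{gap}_e,\qquad \operatorname{gap}_e=\begin{cases}f_e^*\,s_e&s_e\ge0,\\ (u_e-f_e^*)\,|s_e|&s_e<0.\end{cases}$$
Summing along a path in $\tau$ shows that, for all $v,v'$,
$$|(y-y^*)_v-(y-y^*)_{v'}|\le\sum_{e\in\tau}|s_e|\le\operatorname{gap}(y). \tag{2}$$

## 3. The algorithm

Set
$$d=\Big\lfloor\tfrac13\sqrt{\tfrac{\log m}{\log\alpha}}\Big\rfloor,\qquad k=\Big\lfloor \tfrac{m^{1/(d-1)}}{L}\Big\rfloor,\qquad \varepsilon=(2\alpha)^{-d},\qquad \eta=\frac{\varepsilon}{10L},\qquad \Gamma=3^dL^2m .$$
Then $d\to\infty$, and both $\alpha^d$ and $kL$ are $\exp(O(\sqrt{\log m\log\alpha}))=m^{o(1)}$. Since $m^{1/(d-1)}\ge\alpha^{9d}$,
$$(kL)^{d-1}\le m\qquad\text{and}\qquad k^d\ge\alpha^{7d}m. \tag{3}$$

**Phases.** A *phase* aims to turn a potential with gap at most $2\Gamma$ into one with gap at most $\Gamma$. Start with $y=0$ and costs $\lambda c$, where $\lambda=m^{-O(1)}$ is a power of two small enough that the gap is at most $1$. Between phases, double $\lambda$ and $y$. This preserves $f^*$ and doubles $y^*$ and the gap.

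Stop after a phase with $\lambda>2\Gamma$. By (2), rounding the differences of $y/\lambda$ to integers gives the optimal potential for $c$. There are $O(\log m)$ phases. From now on we consider one phase, and $s,y^*,s^*$ refer to its scaled costs.

**Flows from potentials.** Define
$$\omega_e(x)=\frac1{2/u_e+|x|},\qquad F_e(x)=\begin{cases}\omega_e(x)&x\ge0,\\ u_e-\omega_e(x)&x<0.\end{cases}$$
The function $F_e$ decreases from $u_e$ to $0$, and $F_e'=-\omega_e^2$ everywhere.

Each arc stores a weight $w_e$ and a flow value $f_e$. To *refresh* $e$:

- record $\tilde s_e=s_e$;
- set $w_e=\omega_e(s_e)$, rounded down to a short binary fraction with relative error at most $\eta$;
- set $f_e=w_e$ if $s_e\ge0$, and $f_e=u_e-w_e$ otherwise.

Thus $w_e=\min(f_e,u_e-f_e)$. The *excess* $g_v$ is the net inflow of $f$ at $v$ minus $b_v$, so $g(V)=0$. We write $\|\cdot\|_w$ for the seminorm of the undirected graph $(V,E)$ with the current weights.

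**Trees.** We work with weighted rooted trees $T$ whose nodes include $V$. For an edge $a$ of $T$, let $V_a$ be the set of vertices of $V$ below $a$. Each tree edge also has a *sampler*, which returns a random arc of $E$.

For $S\subseteq E$, the tree $\operatorname{Merge}(T,S)$ is $T$ if $S$ is empty. Otherwise it is built as follows.

1. Let $H$ consist of the arcs of $S$, undirected and with their current weights, together with all edges of $T$ on the paths from their endpoints to the root.
2. Sample a hierarchy $R$ of $H$ by Lemma 2. The new tree consists of $R$ and the edges of $T$ not in $H$. Those edges hang below the leaves of $R$ and keep their weights and samplers.
3. The sampler of an edge $a$ of $R$ picks an edge of the cut $\partial X_a$ in $H$, with probability proportional to its weight in $H$. If this is an arc of $S$, it returns that arc. If it is an edge of $T$, it calls the sampler of that edge.

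**The recursion.**

> **Run$(0,T)$.** If some edge $a$ of $T$ has $|g(V_a)|>\varepsilon w_a$, make one *step*:
>
> - Let $t$ be $\eta/w_a$ rounded down to a power of two. Subtract $t\cdot\operatorname{sign}g(V_a)$ from $y_v$ for all $v\in V_a$.
> - Refresh one arc, drawn from the sampler of $a$.
>
> **Run$(j,T)$ for $j\ge1$.**
>
> - Do the following $L$ times (a *block*): let $S$ be the set of arcs refreshed since this call began, and call Run$(j-1,\operatorname{Merge}(T,S))$.
> - With probability $1/k$, return. Otherwise start another block.

The variables $y,w,f$ are global. All merges made directly by one call start from the same tree $T$.

A phase is the single call Run$(d,\varnothing)$ on the empty tree, with $\|\cdot\|_\varnothing=0$. This call begins by refreshing every arc. So it always has $S=E$, and its merges are hierarchies of the whole graph.

## 4. Analysis

### 4.1 Merging

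Say that $T$ *covers* an arc $e$ if, for every tree edge $a$ with $e\in\partial V_a$, the sampler of $a$ returns $e$ with probability at least $w_e/w_a$. Here $w_e$ is the current weight. If $T$ covers all arcs, then summing these probabilities gives $w(\partial V_a)\le w_a$.

**Lemma 4.** Let $T'=\operatorname{Merge}(T,S)$.

(a) For fixed $z\in\mathbb R^V$, we have $\mathbb E\|z\|_{T'}\le\alpha(\|z\|_T+\|z\|_w)$. Also $\|\cdot\|_T\le\|\cdot\|_{T'}$ always.

(b) If $T$ covers all arcs outside $S$, then $T'$ covers all arcs.

*Proof.* (a) The edges outside $H$ and $R$ are common to both trees. For the first claim, extend $z$ optimally to $T$ and apply Lemma 2 to its values on $H$. (Section 4.2 checks the range of the weights.) For the second, extend $z$ optimally to $T'$ and apply (1).

(b) An edge $a$ of $T'$ outside $R$ keeps its set $V_a$, which contains no endpoint of $S$. So the condition for $a$ is inherited from $T$.

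Now let $a$ be an edge of $R$ and let $e=(v,v')\in\partial V_a$. If $e\in S$, the sampler picks it directly with probability $w_e/w_a$. Otherwise, consider the first nodes of $H$ on the paths from $v$ and from $v'$ to the root of $T$. Exactly one of them is in $X_a$. So the path from $v$ to $v'$ in $T$ contains an edge $a'$ of $H$ that lies in $\partial X_a$. The sampler returns $e$ with probability at least $(w_{a'}/w_a)(w_e/w_{a'})=w_e/w_a$. ∎

Weights change only in refreshes. By (b) and induction, every call with $j<d$ starts with a tree that covers all arcs.

### 4.2 There are few steps

An arc is *fresh* if $w_e|s_e-\tilde s_e|\le\varepsilon/10$. The phase *fails* if some arc is not fresh at the end of a step. For the analysis we freeze the state at the first failure: the recursion continues, but it makes no more steps or merges.

We will use the following estimate:
$$w_e|x-\tilde s_e|\le\varepsilon/5\quad\Longrightarrow\quad w_e|x|\le2\ \text{ and }\ |F_e(x)-f_e|\le\varepsilon w_e/2. \tag{4}$$
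The first bound holds because $w_e|\tilde s_e|\le1$. For the second, $1/\omega_e$ is 1-Lipschitz, so $\omega_e\le\frac43w_e$ between $\tilde s_e$ and $x$. Hence $|F_e'|\le2w_e^2$ there, and $|F_e(x)-F_e(\tilde s_e)|\le\frac25\varepsilon w_e$. Rounding adds at most $2\eta w_e$.

**Lemma 5.** A phase makes at most $\alpha^{3d}m$ steps, and $\operatorname{gap}(y)\le6\Gamma$ throughout.

*Proof.* Let
$$\Phi(y)=\operatorname{gap}(y)-\sum_e\ln(1+u_e|s_e|/2).$$
By (2), $1+u_e|s_e|/2\le m^{O(1)}\big(1+\operatorname{gap}(y)/(2m)\big)$. So the sum is at most $O(m\log m)+\operatorname{gap}(y)/2$, and
$$\operatorname{gap}(y)/2-\Gamma\le\Phi(y)\le\operatorname{gap}(y).$$

The term of arc $e$ in $\Phi$ has derivative $f_e^*-F_e(s_e)$ with respect to $s_e$. Hence $\nabla\Phi(y)$ is the excess vector of the flow $(F_e(s_e))_{e\in E}$.

Consider a step on $a$ as a continuous motion. Since $w(\partial V_a)\le w_a$, each $s_e$ moves by at most $\eta/w_e$, so (4) applies throughout. Thus $\Phi$ falls at rate at least
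$$|g(V_a)|-\sum_{e\in\partial V_a}|F_e(s_e)-f_e|\ \ge\ \varepsilon w_a-\varepsilon w_a/2 .$$
The step has length at least $\eta/(2w_a)$, so it lowers $\Phi$ by at least $\varepsilon\eta/4$.

Initially $\Phi\le2\Gamma$, and always $\Phi\ge-\Gamma$. So the gap stays at most $6\Gamma$, and the number of steps is at most $12\Gamma/(\varepsilon\eta)=120L^3\,12^d\alpha^{2d}m\le\alpha^{3d}m$. ∎

By (2), all reduced costs stay polynomially bounded, so all arc weights lie between $m^{-O(1)}$ and $m^{O(1)}$. The same holds for tree weights. Indeed, they are nonempty sums of past arc weights, merges are nested at most $d$ deep, and the total weight of $R$ is at most $2\alpha$ times that of $H$. Every tree has depth at most $d\alpha$, so $H$ has $O(d\alpha|S|)\le m^2$ edges. Thus Lemma 2 applies to every merge.

**Lemma 6.** A phase fails with probability at most $m^2\exp(-L)\le1/m$.

*Proof.* Consider a refresh of an arc $e$. For each later step, let $p=w_e\cdot|\text{change in }s_e|/\eta$. If $p>0$, then $e\in\partial V_a$ and $p\le w_e/w_a$. So, given the past, the step refreshes $e$ with probability at least $p$.

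Since $(1-p)\exp(p)\le1$, the quantity
$$\mathbf 1[e\text{ has not been refreshed again}]\cdot\exp\Big(\sum p\Big)$$
is a nonnegative supermartingale starting at $1$. If $e$ stops being fresh before its next refresh, this quantity exceeds $\exp(L)$. That has probability at most $\exp(-L)$. By Lemma 5 there are at most $m^2$ refreshes, and a union bound finishes the proof. ∎

### 4.3 A phase ends near the optimum

A call at level $0$ is *quiet* if it makes no step. A call at a higher level is *quiet* if all $L$ subcalls in its last block are quiet. Other calls are *loud*.

**Lemma 7.** A call at level $j$ is loud with probability at most $k^{-j}\,\mathbb E[\text{number of steps during the call}]$.

*Proof.* This is clear for $j=0$. For $j\ge1$, whatever happens in a block, it is the last one with probability $1/k$. Therefore
$$\Pr[\text{loud}]=\tfrac1k\,\mathbb E[\text{number of blocks with a loud subcall}]\le\tfrac1k\,\mathbb E[\text{number of loud subcalls}].$$
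Apply induction to each subcall, conditioned on the history before it. ∎

We measure the distance to the optimum by
$$W=\operatorname{gap}(y)+\|y-y^*\|_w ,$$
and set $W=0$ once the phase has failed. By Lemma 5 and (2), we always have $W\le2^L$. The next lemma is the heart of the proof.

**Lemma 8.** Let $\varepsilon_j=(2\alpha)^{j-d}$ and $\beta_j=4\cdot3^jm$. Condition on the history up to the start of a call Run$(j,T)$, with no failure so far. Let $A=\|y-y^*\|_T$ at that moment, and let $W_{\rm end}$ be the value of $W$ when the call returns. Then
$$\mathbb E\big[W_{\rm end}\cdot\mathbf 1[\text{the call is quiet}]\big]\le\varepsilon_jA+\beta_j .$$

*Proof.* **Level $0$.** Suppose the call is quiet. Extend $z=y-y^*$ optimally to $T$. Since $g(V)=0$,
$$g^\top z=\sum_a g(V_a)\,(z_{\text{lower end of }a}-z_{\text{upper end of }a})\le\varepsilon A .$$
On the other hand, $g$ is the net inflow of $f-f^*$, so
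$$g^\top z=\sum_e(f_e-f_e^*)s_e^*+\sum_e(f_e^*-f_e)s_e .$$
Since $(f^*,y^*)$ is an optimal pair and $w_e=\min(f_e,u_e-f_e)$, estimate (4) gives
$$(f_e-f_e^*)s_e^*\ \ge\ w_e|s_e^*|\ \ge\ w_e|s_e-s_e^*|-2 .$$
Again by (4),
$$(f_e^*-f_e)s_e\ \ge\ (f_e^*-F_e(s_e))s_e-1\ =\ \operatorname{gap}_e-\omega_e(s_e)|s_e|-1\ \ge\ \operatorname{gap}_e-2 .$$
Summing over the arcs yields $W-4m\le g^\top z\le\varepsilon A$, as required.

**Level $j\ge1$.** Let $Z$ be the largest value of $\|y-y^*\|_T$ during the call. We first claim that
$$\mathbb EZ\le A+m .$$
For $j=d$ we have $Z=0$. For $j<d$, each step has seminorm at most $\eta\le1$ in its own tree, and hence in $T$ by Lemma 4(a). The expected number of steps is at most the expected number of level-$0$ calls, which is $(kL)^j\le m$ by (3). This proves the claim.

Now condition on the number $N$ of subcalls. It depends only on this call's own coins, so the conditioning does not affect the behaviour of the merges or subcalls. Let $W_i$ be the value of $W$ after $i$ subcalls. For $N-L\le i\le N$, put
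$$x_i=\mathbb E\big[W_i\cdot\mathbf 1[\text{subcalls }N-L+1,\dots,i\text{ are quiet}]\ \big|\ N\big].$$

By Lemma 4(a), given the past and no failure, the tree passed to subcall $i$ gives $y-y^*$ expected seminorm at most $\alpha(\|y-y^*\|_T+W_{i-1})$. Apply the induction hypothesis to that subcall. Since $\alpha\varepsilon_{j-1}=\varepsilon_j/2\le1/2$,
$$x_i\le\tfrac12x_{i-1}+\tfrac12\varepsilon_j\,\mathbb E[Z\mid N]+\beta_{j-1}.$$
Iterating $L$ times from $x_{N-L}\le2^L$ gives
$$x_N\le1+\varepsilon_j\,\mathbb E[Z\mid N]+2\beta_{j-1}.$$
The average over $N$ is at most $\varepsilon_jA+1+m+2\beta_{j-1}\le\varepsilon_jA+\beta_j$. ∎

Apply these lemmas to the top call, where $A=0$.

- It fails with probability at most $1/m$, by Lemma 6.
- It is loud with probability at most $\alpha^{-4d}$, by Lemmas 5 and 7 and (3).
- It is quiet and ends with $W>\Gamma$ with probability at most $\beta_d/\Gamma=4/L^2$, by Lemma 8 and Markov's inequality.

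So, with probability $1-O(L^{-2})$, the phase ends without failure and with gap at most $\Gamma$. All $O(\log m)$ phases succeed with probability $1-o(1)$.

### 4.4 Running time

We keep one tree. A merge modifies it in place, saves the edges it removes, and is undone when the subcall returns. Each node stores its parent, the total excess in its subtree, and an offset. The potential $y_v$ is the sum of the offsets on the path from $v$ to the root. We also keep a list of the edges with $|g(V_a)|>\varepsilon w_a$. When the tree is empty, $y$ and $g$ are stored explicitly.

A step changes one offset, samples from at most $d$ stored lists by binary search, and walks along two root paths to refresh an arc. The depth is at most $d\alpha$, so this costs $\alpha^{O(1)}$.

A merge, or its undoing, replaces the top part of the tree. All other nodes keep their parents and their data. For each vertex of $H$, read two numbers from the outgoing top part: the sum of offsets up to the root, and the excess of the subtree that stays attached to it. One pass over the incoming top part then sets its offsets and excesses so as to preserve these numbers, and updates the list. The samplers' lists $\partial X_a$ have total size at most $2\alpha|E(H)|$. So a merge and its undoing cost $(1+|S|)\alpha^{O(1)}$.

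Let $B=kL$. The number $N$ of subcalls of a call satisfies $\mathbb EN=B$ and $\mathbb EN^2\le2B^2$. Given $N$, a call at level $1\le j<d$ makes at most $NB^{j-1}$ refreshes in expectation. Its own merges therefore cost $B^{j+1}\alpha^{O(1)}$ in expectation. There are $B^{d-j}$ calls at level $j$ in expectation, and the merges of the top call cost $Bm\,\alpha^{O(1)}$. By (3), the expected time of a phase is at most
$$(dB^{d+1}+Bm)\,\alpha^{O(1)}\le mB^2\alpha^{O(1)}=m\exp\!\big(O(\sqrt{\log m\log\alpha})\big).$$

Stop the algorithm if it exceeds ten times the sum of these bounds over all phases. By Markov's inequality it still succeeds with probability at least $9/10-o(1)$. This proves Proposition 3. ∎

## 5. Static trees: proof of Lemma 2

A *centred forest* on $H$ is a rooted forest whose leaves are the vertices of $H$. Each node $X$ has a *centre* $r(X)\in V(H)$, and each leaf is its own centre. We also write $X$ for the set of leaves below the node. Define
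$$\operatorname{cost}(z)=\sum_{X\text{ not a root}}w(\partial X)\,\big|z_{r(X)}-z_{r(\text{parent of }X)}\big| .$$

**Lemma 9.** Let $H$ be as in Lemma 2 and let $\kappa\le m$ be a positive integer. In time $\kappa qL^{O(1)}$ we can sample a centred forest of depth at most $L$, with at most $\max\{1,O(L^3q/\kappa)\}$ roots, such that $\mathbb E\operatorname{cost}(z)=O(L^2)\|z\|_H$ for every $z$.

*Proof.* Suppose we are given numbers $p_e\ge1/q$ with $\sum_ep_e\le4$. Give each edge the length $\ell_e=p_e/w_e$. We first build a forest of the required shape, with a path $P_X$ in $H$ from the centre of each non-root $X$ to the centre of its parent, such that the *congestions*
$$\gamma_e=\frac1{w_e}\sum_{X:\,e\in P_X}w(\partial X)\qquad\text{satisfy}\qquad\sum_ep_e\gamma_e\le32L^2\quad\text{and}\quad\gamma_e\le\kappa. \tag{5}$$

*Ball growing.* To split a vertex set $Y$ with radius $\rho$, run Dijkstra's algorithm in $H[Y]$ from any vertex. Stop as soon as the settled set $X$ satisfies $w(\partial X)\le(L/\rho)\,p(X)$, where $p(X)$ sums $p_e$ over the edges touching $X$. Remove $X$ and repeat, measuring both quantities in the remaining graph. The centre of $X$ is its starting vertex. The total weight cut is at most $L/\rho$ times the sum of $p_e$ over $H[Y]$.

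Each search stops within radius $\rho$. Otherwise every ball $X_t$ of radius $t\le\rho$ violates the stopping rule. Let $h(t)=\int_0^tw(\partial X_{t'})\,dt'$. An edge contributes at most $w_e\ell_e=p_e$ to this integral, so $h(t)\le p(X_t)\le4$. But
$$h'(t)>\frac L\rho\,p(X_t)\ge\frac{L}{2\rho}\Big(h(t)+\frac1q\Big).$$
This gives $h(\rho)+1/q\ge\exp(L/2)/q>5$, a contradiction.

*A tree.* Level $0$ is the single cluster $V(H)$, with any centre and radius $\rho_0=\sum_e\ell_e$. Obtain level $i$ by splitting every cluster of level $i-1$ with radius $\rho_i=2^{-i}\rho_0$. Level $L$ consists of singletons, because $\rho_0/\min_e\ell_e=m^{O(1)}$.

Let $P_X$ follow the shortest-path tree inside the parent of $X$. At level $i$ these paths have length at most $2\rho_i$, and the boundaries in $H$ have total weight at most $2\sum_{i'\le i}4L/\rho_{i'}\le16L/\rho_i$. Hence
$$\sum_ep_e\gamma_e=\sum_Xw(\partial X)\,\ell(P_X)\le32L^2 .$$

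*Avoiding heavy edges.* Call $e$ *heavy* if $\gamma_e>\kappa$. There are at most $32L^2q/\kappa$ heavy edges. If there are none, keep the tree. Otherwise delete every cluster that contains both ends of a heavy edge. This deletes at most $L$ clusters per heavy edge, and no leaf.

For each surviving $X$ whose parent was deleted, end $P_X$ just before its first heavy edge, if it has one. Make $X$ a child of a new root centred at the end of $P_X$, using one root for each such vertex. Each root is centred at an end of a heavy edge or at the centre of a deleted cluster, so there are $O(L^3q/\kappa)$ roots. No path now uses a heavy edge, and no congestion has increased. This proves (5).

The congestions and the new path ends are computed by passes over the shortest-path trees. The construction takes time $qL^{O(1)}$.

*Multiplicative weights.* Run the construction for $\kappa$ rounds. In each round let $x_e=\exp\big(\frac1\kappa\sum_{\text{earlier rounds}}\gamma_e\big)$. Choose $p_e$ between $x_e/\|x\|_1+1/q$ and twice that value, which leaves room for rounding.

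By (5) and the inequality $\exp(t)\le1+2t$ on $[0,1]$, each round multiplies $\|x\|_1$ by at most $1+64L^2/\kappa$. So the average congestion of every edge over the rounds is at most $\ln q+64L^2$. Output the forest of a uniformly random round. The triangle inequality gives $\operatorname{cost}(z)\le\sum_{e=vv'}\gamma_ew_e|z_v-z_{v'}|$, and the lemma follows. ∎

*Proof of Lemma 2.* Let $\kappa=\lceil\exp\sqrt{\log m\log\log m}\,\rceil$ and $H_0=H$. Sample a forest on $H_i$ by Lemma 9, and stop if it has one root. Otherwise contract the leaf set of each root, discard loops, and sparsify to obtain $H_{i+1}$.

Each round multiplies the number of edges by $O(L^4/\kappa)\le\kappa^{-1/2}$. So there are $t=O(\sqrt{\log m/\log\log m})$ rounds. The smallest weight never decreases and the total weight at most doubles per round, so the weights stay in range.

The roots of each forest are the leaves of the next. Stack the forests, and discard any nodes above the lowest common ancestor of all leaves. Weighting each edge by its cut in $H$ gives a hierarchy $R$ of depth at most $tL$, in total time $\kappa qL^{O(1)}$.

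Given $z^0=z$, assign each node $X$ of forest $i$ the value $z^i_{r(X)}$, and let $z^{i+1}$ be the values at its roots. Sparsification never decreases a cut, so
$$\|z\|_R\le\sum_i\operatorname{cost}_i(z^i).$$
An edge of $H_i$ between different trees of the forest lies in $\partial X$ for every node $X$ on the root path of either end. By the triangle inequality, $z^{i+1}$ has seminorm at most $\|z^i\|_{H_i}+\operatorname{cost}_i(z^i)$ in the contracted graph. Sparsification at most doubles this, because $\|z\|=\int w(\partial\{v:z_v>\theta\})\,d\theta$ in any graph. Hence
$$\mathbb E\|z^{i+1}\|_{H_{i+1}}\le O(L^2)\,\mathbb E\|z^i\|_{H_i},\qquad\text{and so}\qquad\mathbb E\|z\|_R\le L^{O(t)}\|z\|_H .$$
Take $\alpha=\kappa L^{O(t)}$. ∎

## 6. Proof of Theorem 1

Loops, isolated vertices and arcs of capacity zero are handled trivially and removed whenever they arise. Let $n$ be the number of vertices.

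### Circulations with polynomially bounded data

We find an integral optimal pair when $b=0$ and the data are bounded by $m^{O(1)}$. Add a vertex $o$ and, for every old vertex $v$, an arc $(o,v)$ of capacity $1$ and cost $0$. No feasible circulation uses these arcs. Perturb this instance as follows.

- Use capacities $u'=3nu$.
- Use demands $b_v=1$ at the old vertices and $b_o=-n$. The new arcs make these feasible.
- Use costs $(n+2)Mc_e+r_e$, where $M=10\sum_eu'_e$ and the $r_e$ are independent and uniform in $\{1,\dots,M\}$.

Fix all costs except that of $e$. The optimal value is a concave piecewise linear function of $r_e$ with integer slopes in $[0,u'_e]$, so it has at most $u'_e$ breakpoints. Two optimal flows can differ on $e$ only if $r_e$ is a breakpoint. So, with probability at least $9/10$, the optimal flow $f^*$ is unique, and hence integral. Assume this.

Let $\tau$ be the set of arcs on which $f^*$ is not a multiple of $3n$. On these arcs $1\le f_e^*\le u'_e-1$. Every nonempty set of old vertices has net inflow in $[1,n]$, so $\tau$ crosses every cut. By uniqueness, $\tau$ contains no cycle. Thus $\tau$ is a spanning tree, and Proposition 3 computes $y^*$.

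For $e\notin\tau$, the reduced cost $s_e^*$ is the perturbed cost of the fundamental cycle of $e$. This is nonzero by uniqueness. So $y^*$ reveals $\tau$ and the values of $f^*$ outside $\tau$.

Let $f$ be the circulation that equals $f^*/(3n)$ outside $\tau$. It is integral and differs from $f^*/(3n)$ by at most $1/3$ on every arc, so $0\le f\le u$. Let $\pi$ be the potential with $\pi_o=0$ whose reduced costs for $c$ vanish on $\tau$. The original cost of a fundamental cycle is either zero or has the sign of its perturbed cost. Therefore $(f,\pi)$ is an optimal pair.

An attempt succeeds with probability at least $1/2$. We check in linear time that its result is an integral optimal pair, and repeat until it is.

### Large costs

Suppose the capacities are polynomially bounded and the costs are arbitrary. If $c=0$, return $(0,0)$. Otherwise recursively find an optimal pair $(f',\pi')$ for $c/2$ rounded toward zero.

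In the residual graph of $f'$, the reduced costs of $c$ under $2\pi'$ are at least $-1$. Cap them at $n$, and find an optimal pair $(h,\pi)$ for this polynomially bounded instance. Every simple directed cycle through a capped arc has positive cost, so $h$ uses no capped arc. Hence $(h,\pi)$ remains optimal when the caps are removed. Augmenting $f'$ by $h$ gives a flow that forms an optimal pair with $2\pi'+\pi$.

### Large capacities

If $u=0$, return $0$. Otherwise recursively find an optimal circulation $f'$ for $u'=\lfloor u/2\rfloor$. Then $2f'$ is optimal for $2u'$.

Let $f$ be an integral optimum for $u$ that is closest to $2f'$ in $\ell_1$. Decompose $f-2f'$ into unit cycles that agree with its signs. Each cycle has negative cost, by the choice of $f$. By the optimality of $2f'$, each cycle must increase an arc with $2f'_e=2u'_e$. Each such arc can be increased only once, since $u_e\le2u'_e+1$. So there are at most $m$ cycles.

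It therefore suffices to solve the residual instance of $2f'$ with capacities capped at $m$. This is the previous case.

### General instances

Subtract the lower capacities and adjust the demands. If some $|b_v|>2mU$, the instance is infeasible. Otherwise add a vertex $o$, an arc $(o,v)$ of capacity $-b_v$ for each $b_v<0$, and an arc $(v,o)$ of capacity $b_v$ for each $b_v>0$. Give these arcs cost $-nC$.

Any simple cycle that increases two new arcs has negative cost. So an optimal circulation saturates the new arcs exactly when the instance is feasible, and it then restricts to a minimum-cost flow.

In total we solve $O(\log(mU)\log(mC))$ polynomially bounded instances, each with $O(m)$ arcs. By a Chernoff bound, the total number of attempts is of the same order with high probability. Each attempt takes time
$$m\exp\!\big(O(\sqrt{\log m\log\alpha})\big)=m\exp\!\big(O((\log m)^{3/4}(\log\log m)^{1/4})\big).$$
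Since $\log(mU)\log(mC)=O(\log^2m\,\log U\log C)$, Theorem 1 follows. ∎
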